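\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\vol}{{\rm vol}}
\newcommand{\hvol}{{\widehat{\rm vol}}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\lct}{{\rm lct}}
\newcommand{\Val}{{\rm Val}}
\newcommand{\avg}{{\rm avg}}
\newcommand{\bin}{{\bf in}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bp}{{\bf p}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
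\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\begin{document}

\title{Mixed Multiplicities and Sharp Stability of Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Li and Xu showed that a K-semistable Koll\'ar component is the only divisorial minimizer of the normalized volume of a klt singularity. We prove that the minimizer, divisorial or not, satisfies a stronger inequality, which bounds log discrepancies from below by a sum of ratios of mixed multiplicities. At a smooth point this is the inequality of Demailly and Pham. It gives the optimal quantitative form of uniqueness: in every dimension, a valuation at Hilbert distance $\rho$ from the minimizer has normalized volume at least $\cosh^2(\rho/2)$ times the minimum. For an arbitrary Koll\'ar component, we identify the best constant in the inequality with the stability threshold. We also determine all cases of equality at a smooth point.
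\end{abstract}

\tableofcontents

\section{Introduction}

All varieties are defined over $\bC$. Let $o\in (X,D)$ be a klt singularity of dimension $n\ge 2$ with local ring $(R,\fm)$. Let $\Val^*_{X,o}$ be the set of real valuations centered at $o$ whose log discrepancy $A(v)=A_{(X,D)}(v)$ is finite. The local theory of K-stability is built on Li's normalized volume $\hvol(v)=A(v)^n\vol(v)$, introduced in \cite{Li18}. Li and Xu \cite[Theorem 1.2]{LX20} proved that a divisor over $o$ minimizes $\hvol$ exactly when it is a K-semistable Koll\'ar component, and that every other divisor then has strictly larger normalized volume.

Their theorem has since been extended to all valuations. A minimizer exists \cite{Blu18}, is quasi-monomial \cite{Xu20} and is unique up to scaling \cite{XZ21} (see also \cite{BLQ24}). Its graded ring is finitely generated \cite{XZ25} and defines a K-semistable log Fano cone \cite{LX18}. These results describe the minimizer, but they do not say by how much another valuation fails to minimize.

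At a smooth point more is known. There the minimizer is $\ord_o$, and its minimality amounts to the inequality $\lct(\fa)^n e(\fa)\ge n^n$ of de Fernex, Ein and Musta\c{t}\u{a} \cite{dFEM04} for $\fm$-primary ideals. Demailly and Pham \cite{DP14} strengthened this to
\begin{equation}\label{e-DP}
\lct(\fa)\ \ge\ \frac{e_0}{e_1}+\frac{e_1}{e_2}+\dots+\frac{e_{n-1}}{e_n},
\end{equation}
where $e_j=e(\fa^{[j]},\fm^{[n-j]})$ are the mixed multiplicities of $\fa$ and $\fm$. The aim of this paper is to show that such an inequality holds on every klt singularity once $\fm$ is replaced by the minimizing valuation, and to deduce a sharp quantitative form of the theorem of Li and Xu.

\subsection{The minimizing valuation}

We write $\fa_\lambda(v)=\{f\in R\mid v(f)\ge\lambda\}$.

\begin{defn}[Relative weights]
For $v_0,v\in\Val^*_{X,o}$ and $0\le j\le n$, put
$$e_j(v_0;v)=\lim_{\lambda\to\infty}\lambda^{-n}\,e\big(\fa_\lambda(v)^{[j]},\fa_\lambda(v_0)^{[n-j]}\big).$$
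The {\bf weights of $v$ relative to $v_0$} are
$$r_j(v_0;v)=\frac{e_{j-1}(v_0;v)}{e_j(v_0;v)}\qquad (1\le j\le n).$$
For an $\fm$-primary ideal $\fa$, we define $e_j(v_0;\fa)$ and $r_j(v_0;\fa)$ by using $\fa^{\lceil\lambda\rceil}$ in place of $\fa_\lambda(v)$.
\end{defn}

One always has $r_1\ge\dots\ge r_n>0$ and $r_1\cdots r_n=\vol(v_0)/\vol(v)$. The weights of a monomial valuation on $\bC^n$ relative to $\ord_o$ are its usual weights. Here is the main theorem.

\begin{thm}\label{t-main}
Let $o\in (X,D)$ be a klt singularity and $v_0\in\Val^*_{X,o}$. The following are equivalent.
\begin{enumerate}
\item[(1)] $v_0$ minimizes $\hvol$.
\item[(2)] Every $v\in\Val^*_{X,o}$ satisfies
\begin{equation}\label{e-main}
A(v)\ \ge\ \frac{A(v_0)}{n}\sum_{j=1}^n r_j(v_0;v).
\end{equation}
\item[(3)] Every $\fm$-primary ideal $\fa$ satisfies
\begin{equation}\label{e-mainideal}
\lct(X,D;\fa)\ \ge\ \frac{A(v_0)}{n}\sum_{j=1}^n r_j(v_0;\fa).
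\end{equation}
\end{enumerate}
In particular, if $v_0=\ord_S$ is divisorial, these inequalities hold if and only if $S$ is a K-semistable Koll\'ar component.
\end{thm}

Condition (1) says that $A(v)/A(v_0)$ is at least the {\it geometric} mean of the relative weights. The theorem replaces it by their {\it arithmetic} mean. No larger function of the weights can be used, since monomial valuations on $\bC^n$ give equality for every choice of $r_1\ge\dots\ge r_n>0$. At a smooth point with $D=0$, \eqref{e-mainideal} is \eqref{e-DP}.

The main new ingredient does not involve discrepancies. Let $\sigma(v_0;\cF)$ be the expected vanishing order of a filtration $\cF$ with respect to $v_0$. This is the $S$-invariant of Xu and Zhuang, normalized so that $\sigma(v_0;v_0)=1$ (see Section \ref{ss-sigma}).

\begin{thmx}\label{t-sigma}
Let $v_0$ be a minimizer of $\hvol$, or the valuation of any Koll\'ar component. Then every filtration $\cF$ of $R$ satisfies
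$$\sigma(v_0;\cF)\ \ge\ \frac1n\sum_{j=1}^n r_j(v_0;\cF).$$
\end{thmx}

For the proof we degenerate $R$ along a general complete intersection flag. This gives a concave function on a simplicial cone, whose restrictions to a chain of faces are controlled by the mixed multiplicities. We then write each point of the cone as a sum of points on these faces.

\bigskip

Next we consider uniqueness. The {\it Hilbert distance} between $v_0,v\in\Val^*_{X,o}$ is
$$\rho(v_0,v)=\log\sup_{0\ne f\in\fm}\frac{v(f)}{v_0(f)}-\log\inf_{0\ne f\in\fm}\frac{v(f)}{v_0(f)}.$$
It is finite, and it vanishes exactly when $v$ and $v_0$ are proportional.

\begin{thmx}\label{t-cosh}
Let $v_0$ be a minimizer of $\hvol$ on a klt singularity. Then every $v\in\Val^*_{X,o}$ satisfies
$$\hvol(v)\ \ge\ \cosh^2\!\Big(\frac{\rho(v_0,v)}{2}\Big)\cdot\hvol(v_0).$$
Equality occurs in every dimension $n\ge2$ and for every value of $\rho$, both at a smooth point and at an ordinary double point.
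\end{thmx}

Thus if $\hvol(v)\le(1+\epsilon)\hvol(v_0)$, then $\rho(v_0,v)\le2\sqrt\epsilon$. This bound depends neither on the singularity nor on its dimension.

\subsection{Koll\'ar components}

There is a version of \eqref{e-main} for every Koll\'ar component $S$, semistable or not. It recovers the stability threshold $\delta(S,\Delta_S)$ of the log Fano pair $(S,\Delta_S)$.

\begin{thmx}\label{t-delta}
Let $S$ be a Koll\'ar component over $o\in(X,D)$. Then $\delta(S,\Delta_S)$ is the largest real number $c$ such that
\begin{equation}\label{e-delta}
\frac{A(v)}{A(\ord_S)}\ \ge\ r_n+\frac cn\sum_{j=1}^n(r_j-r_n)
\end{equation}
for all $v\in\Val^*_{X,o}$, where $r_j=r_j(\ord_S;v)$.
\end{thmx}

Since K-semistability means $\delta\ge1$, the criterion of Li and Xu corresponds to the value $c=1$. The other values give the following.

\begin{cor}\label{c-delta}
Let $S$ be a Koll\'ar component and $\delta=\delta(S,\Delta_S)$.
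\begin{enumerate}
\item[(1)] $(S,\Delta_S)$ is K-stable if and only if there is $c>0$ such that
$$\hvol(v)\ge\big(1+c\,\rho(\ord_S,v)\big)\,\hvol(\ord_S)\qquad\mbox{for all }v\in\Val^*_{X,o}.$$
\item[(2)] If $\delta\le1$ and $v^{\rm m}$ is a minimizer, then $e^{\rho(\ord_S,v^{\rm m})}\le 1+n(n-1)(\delta^{-1}-1)$.
\end{enumerate}
\end{cor}

\subsection{The case of equality}

\begin{thmx}\label{t-equal}
Let $o\in X$ be a smooth point, $D=0$ and $v_0=\ord_o$.
\begin{enumerate}
\item[(1)] Equality holds in \eqref{e-main} if and only if $v$ is monomial in some regular system of parameters.
\item[(2)] Equality holds in \eqref{e-DP} if and only if $\fa$ has the same integral closure as $(z_1^{d_1},\dots,z_n^{d_n})$, for some regular system of parameters $z_1,\dots,z_n$ and positive integers $d_i$.
\end{enumerate}
\end{thmx}

Part (2) was proved by Bivi\`a-Ausina \cite{Biv17} when $\fa$ and its term ideal have the same log canonical threshold, and by Baily \cite{Bai} for homogeneous ideals.

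If the minimizer is a K-stable Koll\'ar component, Theorem \ref{t-delta} shows that only its multiples give equality in \eqref{e-main}. For the remaining singularities we do not classify the cases of equality. Some are exhibited in Section \ref{s-exam}.

\bigskip

Section \ref{s-pre} collects background material. Theorem \ref{t-sigma} is proved in Section \ref{s-sigma}, and Theorems \ref{t-main} and \ref{t-cosh} in Section \ref{s-min}. Section \ref{s-delta} treats Koll\'ar components, Section \ref{s-equal} proves Theorem \ref{t-equal}, and Section \ref{s-exam} contains examples.

\vspace{5mm}

\noindent{\it History:} The bound of $\sigma$ by the geometric mean of the weights appears in the proof of \cite[Theorem 3.7]{XZ21}. We use the K-semistability of the minimizer proved in that paper, and its argument with basis type divisors. The use of a lexicographic degeneration along a general flag to keep track of mixed multiplicities comes from \cite{DP14}. That complete intersection flags give simplices as Okounkov bodies was observed in \cite{AKL14}. Theorem \ref{t-sigma} is similar in form to Zhang's inequality on successive minima \cite{Zha95}. The variation of the volume in Section \ref{s-delta} follows \cite{Li17}. For cones, Trung and Truong \cite[Theorem D]{TT26} recently found sharp bounds for the minimum of $\hvol$ in terms of the stability threshold of the base. Their lower bound also follows from Theorem \ref{t-delta} (see Remark \ref{r-TT}).

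\section{Preliminary}\label{s-pre}

\noindent{\bf Notation and Conventions:} Our terminology is that of \cite{Kol13,Laz04}, and $D$ is an effective $\bQ$-divisor. Log discrepancies of valuations are defined as in \cite{JM12,BdFFU15}. We write $\ell$ for length, $e(\cdot)$ for multiplicity, and $|\xi|$ for the sum of the coordinates of $\xi\in\bR^j_{\ge0}$. General elements of an ideal are successively chosen general $\bC$-linear combinations of fixed generators.

A {\it filtration} $\cF$ is a decreasing family of $\fm$-primary ideals $\cF^\lambda$ $(\lambda>0)$ such that $\cF^\lambda\cF^{\lambda'}\subset\cF^{\lambda+\lambda'}$ and $\cF^\lambda\subset\fm^{\lceil c\lambda\rceil}$ for some fixed $c>0$. An $\fm$-primary ideal $\fa$ gives the filtration $\fa^{\lceil\lambda\rceil}$. A valuation $v\in\Val^*_{X,o}$ gives the filtration $\fa_\lambda(v)$, by the Izumi inequality of \cite[Theorem 3.1]{Li18}.

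\subsection{Mixed multiplicities}

The mixed multiplicity $e(\fa_1,\dots,\fa_n)$ of $\fm$-primary ideals is symmetric, is additive under products in each entry, does not increase when an entry is enlarged, and depends only on integral closures. The symbol $\fa^{[j]}$ means that $\fa$ is repeated $j$ times. We need three more facts, for which see \cite[Chapter 17]{SH06}.
\begin{enumerate}
\item[(M1)] (Teissier, Rees--Sharp) The sequence $j\mapsto e(\fa^{[j]},\fb^{[n-j]})$ is log convex.
\item[(M2)] (Risler--Teissier) For $j\ge1$ and general $b_{j+1},\dots,b_n\in\fb$, the multiplicity of $\fa$ in the $j$-dimensional ring $R/(b_{j+1},\dots,b_n)$ is $e(\fa^{[j]},\fb^{[n-j]})$.
\item[(M3)] If $f_i\in\fa_i$ form a system of parameters, then $e(\fa_1,\dots,\fa_n)\le e\big((f_1,\dots,f_n)\big)$.
\end{enumerate}
We also use Cutkosky's theorem \cite{Cut14}: for a graded family $I_k$ of ideals primary to the maximal ideal of an analytically unramified local ring $B$ of dimension $d\ge1$, the following limits exist and are equal:
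\begin{equation}\label{e-cut}
\lim_{k\to\infty}\frac{d!\,\ell(B/I_k)}{k^d}=\lim_{k\to\infty}\frac{e(I_k)}{k^d}.
\end{equation}

For $v_0\in\Val^*_{X,o}$ and a filtration $\cF$, put (cf. \cite{CSS19})
\begin{equation}\label{e-ej}
e_j(v_0;\cF)=\inf_{\lambda,\mu>0}\frac{e\big((\cF^\lambda)^{[j]},\fa_\mu(v_0)^{[n-j]}\big)}{\lambda^j\mu^{n-j}}>0,\qquad r_j(v_0;\cF)=\frac{e_{j-1}(v_0;\cF)}{e_j(v_0;\cF)}.
\end{equation}
We have $\cF^{\lambda'}\supset(\cF^\lambda)^{\lceil\lambda'/\lambda\rceil}$, and similarly for $v_0$. Hence the infimum is also the limit as $\lambda,\mu\to\infty$, taken jointly or in either order, and \eqref{e-ej} agrees with the definition in the introduction. By (M1), $r_1\ge\dots\ge r_n$. By \eqref{e-cut}, $e_0(v_0;\cF)=\vol(v_0)$. For two valuations, $e_j(v_0;v)=e_{n-j}(v;v_0)$. Therefore
\begin{equation}\label{e-prod}
\prod_{j=1}^n r_j(v_0;v)=\frac{\vol(v_0)}{\vol(v)},\qquad r_j(v;v_0)=\frac1{r_{n+1-j}(v_0;v)}.
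\end{equation}

\begin{lem}\label{l-extreme}
For $v_0,v\in\Val^*_{X,o}$ and an $\fm$-primary ideal $\fa$, we have
$$r_1(v_0;\fa)=\frac1{v_0(\fa)},\qquad r_1(v_0;v)=\sup_{0\ne f\in\fm}\frac{v(f)}{v_0(f)},\qquad r_n(v_0;v)=\inf_{0\ne f\in\fm}\frac{v(f)}{v_0(f)}.$$
In particular, $\rho(v_0,v)=\log(r_1/r_n)$.
\end{lem}

\begin{proof}
Put $a=v_0(\fa)$ and $\fc_k=\fa_{ka}(v_0)$. Since $\fa^k\subset\fc_k$, we have $k\,e(\fa,\fc_k^{[n-1]})\ge e(\fc_k)$. Letting $k\to\infty$ gives $e_1(v_0;\fa)\ge a\,\vol(v_0)$.

For the opposite inequality, take a general $f\in\fa$. Then $v_0(f)=a$. The ring $B=R/(f)$ is reduced, by Bertini's theorem and the normality of $R$, so it is analytically unramified. Apply (M3) to $f$ and to $n-1$ elements of $\fc_k$ generating a reduction of $\fc_kB$. This gives $e(\fa,\fc_k^{[n-1]})\le e(\fc_kB)$. Since $(\fc_k:f)=\fc_{k-1}$,
$$\sum_{i=1}^k\ell(B/\fc_iB)=\ell(R/\fc_k)=\frac{a^n\vol(v_0)}{n!}k^n+o(k^n).$$
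So the limits \eqref{e-cut} for the family $\fc_kB$ are equal to $a^n\vol(v_0)$. It follows that $e_1(v_0;\fa)\le a\,\vol(v_0)$, which proves the first formula.

Applying it to the ideals $\fa_\lambda(v)$, we get
$$\frac{e_1(v_0;v)}{\vol(v_0)}=\inf_\lambda\frac{v_0(\fa_\lambda(v))}{\lambda}=\inf_{0\ne f\in\fm}\frac{v_0(f)}{v(f)}.$$
This is the second formula, and the third follows from \eqref{e-prod}.
\end{proof}

\subsection{K-semistability of valuations}\label{ss-sigma}

For $v_0\in\Val^*_{X,o}$, a filtration $\cF$ and a real number $k>0$, put
$$T_k(v_0;\cF)=\sum_{i=1}^\infty\ell\Big(\frac{\cF^i+\fa_k(v_0)}{\fa_k(v_0)}\Big),\qquad
\sigma(v_0;\cF)=\frac{(n+1)!}{n\,\vol(v_0)}\liminf_{k\to\infty}\frac{T_k(v_0;\cF)}{k^{n+1}}.$$
For $v\in\Val^*_{X,o}$, the product $A(v_0)\,\sigma(v_0;v)$ is the invariant $S(v_0;v)$ of \cite[Section 3.1]{XZ21}.

\begin{lem}\label{l-cont}
The numbers $\sigma(v_0;\cF)$ and $r_j(v_0;\cF)$ are homogeneous of degree $-1$ in $v_0$. If $v_i\in\Val^*_{X,o}$ satisfy $c_i^{-1}v_0\le v_i\le c_iv_0$ on $R$ with $c_i\to1$, then $\sigma(v_i;\cF)\to\sigma(v_0;\cF)$ and $r_j(v_i;\cF)\to r_j(v_0;\cF)$.
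\end{lem}

\begin{proof}
The quantities $\liminf_k T_k/k^{n+1}$ and $e_j$ do not increase when $v_0$ increases. They are homogeneous in $v_0$, of degrees $-n-1$ and $j-n$ respectively.
\end{proof}

\begin{thm}\label{t-known}
A minimizer $v_0$ of $\hvol$ exists \cite{Blu18}, and it has the following properties.
\begin{enumerate}
\item[(1)] {\rm(\cite[Theorem 3.10]{XZ21})} $A(v)\ge A(v_0)\,\sigma(v_0;v)$ for all $v\in\Val^*_{X,o}$.
\item[(2)] {\rm(\cite{Xu20,XZ25,LX18})} On some log smooth model, $v_0$ is a monomial valuation with positive $\bQ$-linearly independent weights. The monomial valuations with sufficiently close rational weights are multiples of valuations of Koll\'ar components.
\end{enumerate}
\end{thm}

By (2), a minimizer is a limit, in the sense of Lemma \ref{l-cont}, of multiples of valuations of Koll\'ar components.

\subsection{Properties of Koll\'ar components}\label{ss-kollar}

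A prime divisor $S$ over $o$ is a {\it Koll\'ar component} if there is a projective birational morphism $\pi\colon Y\to X$, an isomorphism over $X\setminus\{o\}$, such that $\pi^{-1}(o)=S$, the divisor $-S$ is $\bQ$-Cartier and $\pi$-ample, and $(Y,S+D_Y)$ is plt. Here $D_Y=\pi_*^{-1}D$. Put $A_0=A(\ord_S)$ and $L=-S|_S$, and define $\Delta_S$ by $K_S+\Delta_S=(K_Y+S+D_Y)|_S$. Then $-(K_S+\Delta_S)\sim_\bQ A_0L$ and $\vol(\ord_S)=L^{n-1}$. For sufficiently divisible $k$,
$$\fa_k(\ord_S)\cO_Y=\cO_Y(-kS),\qquad \fa_k(\ord_S)/\fa_{k+1}(\ord_S)=H^0(S,kL);$$
see \cite[Section 2]{LX20}. Every $v\in\Val^*_{X,o}$ has its center on $Y$ inside $S$, and
\begin{equation}\label{e-AY}
A(v)=A_{(Y,S+D_Y)}(v)+A_0\,v(S),\qquad v(S)=r_n(\ord_S;v).
\end{equation}
The first identity holds because $K_Y+S+D_Y=\pi^*(K_X+D)+A_0S$. For the second, note that $v(f)\ge v(S)\,\ord_S(f)$, with equality when $f$ generates $\cO_Y(-kS)$ at the center of $v$, and use Lemma \ref{l-extreme}.

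Fix an admissible flag on $S$, with valuation $\bar\nu$, and let $P$ be the Okounkov body of $L$. A linearly bounded multiplicative filtration $\cG$ of the section ring of $L$ has a {\it concave transform} \cite{BC11,BJ20}. This is the least upper semicontinuous concave function $G$ on $P$ such that $G(\bar\nu(s)/k)\ge\lambda/k$ for all nonzero $s\in\cG^\lambda H^0(S,kL)$.

A prime divisor $F$ over $S$ gives a concave transform $G_F\ge0$. By \cite{FO18,BJ20},
\begin{equation}\label{e-deltadef}
\delta(S,\Delta_S)=\inf_F\frac{A_{(S,\Delta_S)}(F)}{A_0\,\avg_P\,G_F},
\end{equation}
where $\avg_P$ denotes the mean value over $P$. This number is also the limit, as $k\to\infty$, of the infimum of the log canonical thresholds of the $k$-basis type divisors of $(S,\Delta_S)$. The pair is K-semistable if and only if $\delta\ge1$. By \cite{LXZ22}, it is K-stable if and only if $\delta>1$.

A valuation $v\in\Val^*_{X,o}$ filters $H^0(S,kL)$ by the images of $\fa_\lambda(v)\cap\fa_k(\ord_S)$. Let $G_v$ be the concave transform. Then
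\begin{equation}\label{e-transform}
\sigma(\ord_S;v)=\avg_P\,G_v,\qquad \vol(v)=\vol(\ord_S)\cdot\avg_P\,G_v^{-n}.
\end{equation}
The first identity is shown in the proof of \cite[Theorem 3.6]{XZ21}. The second is Li's volume formula \cite{Li17}, applied to the initial ideals of the $\fa_\lambda(v)$, which have the same colengths (see \cite[Sections 4.1 and 4.2]{LX20}).

\subsection{Semigroups}

\begin{lem}[{\cite[Theorem 1.6]{KK12}}]\label{l-KK}
Let $\Gamma\subset\bN^N$ be a semigroup which generates the group $\bZ^N$, and let $K$ be the closed convex cone it spans. If $K'$ is a closed cone and $K'\setminus\{0\}$ lies in the interior of $K$, then all but finitely many lattice points of $K'$ belong to $\Gamma$.
\end{lem}

\section{Expected vanishing order and mixed multiplicities}\label{s-sigma}

\subsection{An inequality for concave functions}

We regard $\bR^j$ as the subspace $\bR^j\times\{0\}$ of $\bR^n$, and denote its Lebesgue measure by $\vol_j$.

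\begin{lem}\label{l-convex}
Let $g\colon\bR^n_{\ge0}\to\bR_{\ge0}$ be concave and homogeneous of degree one, and let $r_1\ge\dots\ge r_n>0$. Assume that
\begin{equation}\label{e-faces}
j!\,\vol_j\{\xi\in\bR^j_{\ge0}\mid g(\xi)<1\}\le\frac1{r_1\cdots r_j}\qquad(1\le j\le n).
\end{equation}
Then $\int_{\bR^n_{\ge0}}g(\xi)e^{-|\xi|}d\xi\ge r_1+\dots+r_n$.
\end{lem}

\begin{proof}
Define $g_j(\xi_1,\dots,\xi_j)=g(\xi_1/r_1,\dots,\xi_j/r_j,0,\dots,0)$. By homogeneity and \eqref{e-faces},
$$\int_{\bR^j_{\ge0}}e^{-g_j}d\xi=j!\,\vol_j\{g_j<1\}\le1.$$
Integrating the inequality $e^{-g_j}\ge e^{-|\xi|}(1+|\xi|-g_j)$, we obtain
\begin{equation}\label{e-gibbs}
\int_{\bR^j_{\ge0}}g_j\,e^{-|\xi|}d\xi\ \ge\ \int_{\bR^j_{\ge0}}|\xi|\,e^{-|\xi|}d\xi=j.
\end{equation}
Put $r_{n+1}=0$. Every $\xi\in\bR^n_{\ge0}$ decomposes as
$$\xi=\sum_{j=1}^n(r_j-r_{j+1})\Big(\frac{\xi_1}{r_1},\dots,\frac{\xi_j}{r_j},0,\dots,0\Big).$$
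The coefficients are nonnegative and $g$ is superadditive, so $g\ge\sum_j(r_j-r_{j+1})g_j$. The measure $e^{-|\xi|}d\xi$ is a product of probability measures. Hence \eqref{e-gibbs} gives
$$\int_{\bR^n_{\ge0}} g\,e^{-|\xi|}d\xi\ \ge\ \sum_{j=1}^n j\,(r_j-r_{j+1})=\sum_{j=1}^nr_j.\qedhere$$
\end{proof}

\subsection{Degeneration to a simplicial cone}

\begin{prop}\label{p-ideal}
Let $S$ be a Koll\'ar component and $\fa$ an $\fm$-primary ideal. Then
$$\sigma(\ord_S;\fa)\ge\frac1n\sum_{j=1}^nr_j(\ord_S;\fa).$$
\end{prop}

\begin{proof}
We use the notation of Section \ref{ss-kollar}, and abbreviate $e_j=e_j(\ord_S;\fa)$ and $r_j=r_j(\ord_S;\fa)$. Choose $m$ so divisible that $mS$ is Cartier and $\fb=\fa_m(\ord_S)$ satisfies $\fb^l=\fa_{lm}(\ord_S)$ for all $l\ge1$. Then $Y$ is the blow up of $\fb$, and $\fb\cO_Y=\cO_Y(-mS)$. With $q=(mL)^{n-1}$, we have
\begin{equation}\label{e-norm}
e_0=\frac q{m^{n-1}},\qquad e_j=\frac{e(\fa^{[j]},\fb^{[n-j]})}{m^{n-j}}.
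\end{equation}

\noindent{\bf Step 1: The flag.}
Fix $h\in\fa$ with $\ord_S(h)=\ord_S(\fa)$. Choose general elements $b_n,\dots,b_3\in\fb$ (none if $n=2$), and write ${\rm div}_Y(b_i)=mS+H_i$. By Bertini's theorem, $Z=S\cap H_3\cap\dots\cap H_n$ is an integral curve of degree $q$ with respect to $mL$. At a general point $y\in Z$, the variety $Y$ is smooth, the divisors $S,H_3,\dots,H_n$ are smooth and transversal, and ${\rm div}_Y(h)$ is a multiple of $S$.

Let $b\in\fb$ generate $\fb\cO_{Y,y}$. Choose regular parameters $z_1,\dots,z_n$ at $y$ such that $S=(z_1=0)$ and $z_i=b_i/b$ for $i\ge3$. Order the exponents $\beta\in\bN^n$ lexicographically according to
$$(\beta_n,\beta_{n-1},\dots,\beta_3,\beta_1,\beta_2).$$
For $0\ne f\in R$, let $\nu(f)$ be the least exponent in the expansion of $f$ in $\bC[[z_1,\dots,z_n]]$. Then $\nu$ is a valuation. In particular, a nontrivial linear combination of elements with distinct values has one of these values. The first coordinate of $\nu$ satisfies
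\begin{equation}\label{e-first}
\nu_1(f)\ge\ord_S(f).
\end{equation}

\noindent{\bf Step 2: The cone.}
Let $\Sigma=\nu(R\setminus\{0\})$, and let $\bu_1,\dots,\bu_n$ be the standard basis of $\bZ^n$. Put
$$\bp_1=\bu_1,\qquad \bp_2=\bu_1+\frac qm\bu_2,\qquad \bp_i=\bu_1+\frac1m\bu_i\quad(i\ge3).$$
Let $C_j\subset\bR^j$ be the cone spanned by $\bp_1,\dots,\bp_j$. We claim that for $j\ge2$ the semigroup $\Sigma\cap\bZ^j$ generates $\bZ^j$, and that its closed convex cone contains $C_j$.

The ring $\cO_{Y,y}$ is a localization of $R[\fb/b]$. So each $z_i$ is a quotient $f/f'$ with $f,f'\in\fb^l$ for some $l$, where $f'/b^l$ is a unit at $y$. Thus $lm\bu_1$ and $lm\bu_1+\bu_i$ lie in $\Sigma$, which proves the first assertion.

For the second, we have $\nu(b)=m\bp_1$ and $\nu(b_i)=m\bp_i$ for $i\ge3$. For $l\gg0$, the map $\fb^l\to H^0(Z,lmL)$ is surjective by Serre vanishing. By Riemann--Roch on the integral curve $Z$, some nonzero section vanishes at $y$ to order $lq+O(1)$. A lift $f\in\fb^l$ of this section has $\nu(f)=lm\bu_1+(lq+O(1))\bu_2$. So $\bp_2$ lies in the closed cone of $\Sigma\cap\bZ^2$, and the claim follows.

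We use coordinates $\xi\in\bR^n_{\ge0}$ on $C_n$, given by $x=\sum\xi_i\bp_i$. Then $x_1=|\xi|$, and for $j\ge2$ the Lebesgue measure on $C_j$ is
\begin{equation}\label{e-jac}
dx=\frac q{m^{j-1}}\,d\xi.
\end{equation}

Consider the semigroup $\Gamma=\{(\nu(f),i)\mid i\in\bN,\ 0\ne f\in\fa^i\}$. It contains $\Sigma\times\{0\}$ and $(\nu(h),1)$, so it generates $\bZ^{n+1}$. Let $K$ be its closed convex cone, and define
$$g(x)=\max\{s\mid(x,s)\in K\}\qquad(x\in C_n).$$
By the claim and \eqref{e-first}, $0\le g(x)\le x_1/\ord_S(\fa)$. The function $g$ is concave and homogeneous of degree one. Since $\nu(h)=\ord_S(\fa)\,\bp_1$, Lemma \ref{l-extreme} gives
\begin{equation}\label{e-ray}
g(\bp_1)=\frac1{\ord_S(\fa)}=r_1.
\end{equation}
In particular, $g$ is positive on the interior of $C_n$.

\medskip

\noindent{\bf Step 3: The faces.}
We verify \eqref{e-faces} in the coordinates $\xi$. For $j=1$ it is \eqref{e-ray}. Let $j\ge2$, and let $\lambda$ be a positive integer. For each $x$ in
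$$\Lambda_\lambda=\{x\in\Sigma\cap C_j\mid g(x)<\lambda\},$$
choose $f_x\in R$ with $\nu(f_x)=x$. These elements are linearly independent modulo $\fa^\lambda+(b_{j+1},\dots,b_n)$.

Indeed, let $f$ be a nontrivial linear combination of them, so that $\nu(f)\in\Lambda_\lambda$. Suppose $f=f'+f''$ with $f'\in\fa^\lambda$ and $f''\in(b_{j+1},\dots,b_n)$. By our choice of order, every exponent occurring in $f''$ is larger than every element of $\bN^j$. So $\nu(f')=\nu(f)$. This gives $g(\nu(f))\ge\lambda$, a contradiction.

By (M2), it follows that
$$\limsup_{\lambda\to\infty}\frac{j!\,\#\Lambda_\lambda}{\lambda^j}\le e(\fa^{[j]},\fb^{[n-j]}).$$
The set $\{g<1\}$ meets the relative interior of $C_j$ in an open subset of $\bR^j$. Exhaust this subset by finite unions of closed cubes, and apply Lemma \ref{l-KK} to $\Sigma\cap\bZ^j$. We see that its volume in the coordinates $x$ is at most $\liminf_\lambda\#\Lambda_\lambda/\lambda^j$. Now \eqref{e-jac} and \eqref{e-norm} give
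$$j!\,\vol_j\{\xi\in\bR^j_{\ge0}\mid g<1\}\le\frac{m^{j-1}}q\,e(\fa^{[j]},\fb^{[n-j]})=\frac{e_j}{e_0}=\frac1{r_1\cdots r_j}.$$

\noindent{\bf Step 4: The expected vanishing order.}
Fix $0<\epsilon<\frac12$ and a closed convex cone $C'$ such that $C'\setminus\{0\}$ lies in the interior of $C_n$. Apart from the origin, the closed cone
$$\{(x,s)\mid x\in C',\ \epsilon g(x)\le s\le(1-\epsilon)g(x)\}$$
lies in the interior of $K$. By Lemma \ref{l-KK}, for all but finitely many lattice points $x\in C'$ there is
$$h_x\in\fa^{\lfloor(1-\epsilon)g(x)\rfloor}\qquad\mbox{with}\qquad\nu(h_x)=x.$$
By \eqref{e-first}, the elements $h_x$ with $x_1<k$ are linearly independent modulo $\fa_k(\ord_S)$. Therefore
$$T_k(\ord_S;\fa)\ \ge\sum_{x\in C'\cap\bZ^n,\ x_1<k}\lfloor(1-\epsilon)g(x)\rfloor-O(1).$$
Divide by $k^{n+1}$ and let $k\to\infty$. Then let $\epsilon\to0$ and let $C'$ exhaust the interior of $C_n$. Since $dx=e_0\,d\xi$ on $C_n$, we get
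$$\liminf_{k\to\infty}\frac{T_k(\ord_S;\fa)}{k^{n+1}}\ \ge\ e_0\int_{|\xi|<1}g\,d\xi=\frac{e_0}{(n+1)!}\int_{\bR^n_{\ge0}}g\,e^{-|\xi|}d\xi.$$
As $e_0=\vol(\ord_S)$, this says that $n\,\sigma(\ord_S;\fa)\ge\int g\,e^{-|\xi|}d\xi$. Step 3 and Lemma \ref{l-convex} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t-sigma}}

\begin{proof}[Proof of Theorem \ref{t-sigma}]
By Theorem \ref{t-known}(2) and Lemma \ref{l-cont}, we may assume that $v_0=\ord_S$ for a Koll\'ar component $S$. Let $\lambda$ be a positive integer, and regard $\cF^\lambda$ as a single ideal. Since $\cF^i\supset(\cF^\lambda)^{\lceil i/\lambda\rceil}$, we have $T_k(v_0;\cF)\ge\lambda\,T_k(v_0;\cF^\lambda)$. By Proposition \ref{p-ideal},
$$\sigma(v_0;\cF)\ge\lambda\,\sigma(v_0;\cF^\lambda)\ge\frac1n\sum_{j=1}^n\lambda\,r_j(v_0;\cF^\lambda).$$
As $\lambda\to\infty$, we have $\lambda^{-j}e_j(v_0;\cF^\lambda)\to e_j(v_0;\cF)$, and hence $\lambda\,r_j(v_0;\cF^\lambda)\to r_j(v_0;\cF)$.
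\end{proof}

\section{The minimizer and its uniqueness}\label{s-min}

\begin{proof}[Proof of Theorem \ref{t-main}]
Let $v_0$ be a minimizer. Theorem \ref{t-known}(1) and Theorem \ref{t-sigma} give
\begin{equation}\label{e-chain}
A(v)\ \ge\ A(v_0)\,\sigma(v_0;v)\ \ge\ \frac{A(v_0)}n\sum_{j=1}^nr_j(v_0;v),
\end{equation}
which is (2). Given $\fa$, choose a divisorial valuation $v$ computing $\lct(X,D;\fa)$, scaled so that $v(\fa)=1$. It is centered at $o$, and $\fa^i\subset\fa_i(v)$ for all $i$. So
$$\lct(X,D;\fa)=A(v)\ge A(v_0)\,\sigma(v_0;v)\ge A(v_0)\,\sigma(v_0;\fa),$$
and (3) follows from Theorem \ref{t-sigma}.

Conversely, by the inequality of arithmetic and geometric means and \eqref{e-prod}, condition (2) gives $\hvol(v)\ge\hvol(v_0)$ for all $v$. In the same way, (3) gives $\lct(X,D;\fa)^ne(\fa)\ge\hvol(v_0)$ for all $\fa$. The infimum of the left hand side is the minimum of $\hvol$, by \cite[Theorem 27]{Liu18}. So each of (2) and (3) implies (1). The last assertion follows from \cite[Theorem 1.2]{LX20}.
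\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cosh}]
Put $r_j=r_j(v_0;v)$ and $\bar r=\frac1n\sum r_j$. Replacing both $r_1$ and $r_n$ by $\frac12(r_1+r_n)$ does not change $\bar r$. Hence
$$\bar r^{\,n}\ge\Big(\frac{r_1+r_n}2\Big)^2r_2\cdots r_{n-1}.$$
By Lemma \ref{l-extreme}, this means that
\begin{equation}\label{e-amgm}
\frac{\bar r^{\,n}}{r_1\cdots r_n}\ \ge\ \frac{(r_1+r_n)^2}{4r_1r_n}=\cosh^2\!\Big(\frac{\rho(v_0,v)}2\Big).
\end{equation}
By \eqref{e-main} and \eqref{e-prod}, the left hand side is at most $\hvol(v)/\hvol(v_0)$. The cases of equality are given in Section \ref{s-exam}.
\end{proof}

\section{The stability threshold of a Koll\'ar component}\label{s-delta}

In this section $S$ is a Koll\'ar component, $\delta=\delta(S,\Delta_S)$, and we keep the notation of Section \ref{ss-kollar}. We first move $\ord_S$ in the direction of a divisor over $S$.

\begin{lem}\label{l-variation}
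Let $F$ be a prime divisor over $S$. For $0<\epsilon\ll1$ there are valuations $w_\epsilon\in\Val^*_{X,o}$ with $w_\epsilon(S)=1$ and $A(w_\epsilon)=A_0+\epsilon A_{(S,\Delta_S)}(F)$, such that
$$\gamma_\epsilon:=\Big(\frac{\vol(\ord_S)}{\vol(w_\epsilon)}\Big)^{1/n}\ \ge\ 1+\epsilon\,\avg_P\,G_F+o(\epsilon).$$
\end{lem}

\begin{proof}
Choose a log resolution $W\to Y$ of $(Y,S+D_Y)$ such that $F$ is a divisor on the strict transform $S_W$ of $S$. Near the generic point of $F$, write $F=S_W\cap E$ with $E$ smooth and transversal to $S_W$. If another exceptional or boundary divisor contains $F$, we take $E$ to be that divisor.

Near this point, the pull back of $S$ is $S_W+aE$ for some $a\ge0$. By adjunction, the crepant pull back of $(Y,S+D_Y)$ has boundary $S_W+(1-A_{(S,\Delta_S)}(F))E$. Let $w_\epsilon$ be the monomial valuation with weights $(1-a\epsilon,\epsilon)$ along $(S_W,E)$. Then $w_\epsilon(S)=1$, and \eqref{e-AY} gives the formula for $A(w_\epsilon)$. Moreover $w_\epsilon\ge\ord_S$ on $R$, so $G_{w_\epsilon}\ge1$.

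Let $0\ne s\in H^0(S,kL)$, with $k$ sufficiently divisible, and let $f\in R$ be a lift. Then ${\rm div}_Y(f)=kS+H$, where $H|_S={\rm div}(s)$. Hence
$$w_\epsilon(f)=k+\epsilon\,\ord_F(s)\qquad\mbox{as soon as }\ \epsilon\,\ord_F(s)\le1-a\epsilon.$$
At an interior point $x$ of $P$, the value $G_F(x)$ is the supremum of the sums $\sum t_i\,\ord_F(s_i)/k_i$, over all finite convex combinations $x=\sum t_i\,\bar\nu(s_i)/k_i$. Since $G_{w_\epsilon}$ is concave, it follows that
$$\liminf_{\epsilon\to0}\frac{G_{w_\epsilon}(x)-1}\epsilon\ge G_F(x).$$
Apply Fatou's lemma to the nonnegative functions $(1-G_{w_\epsilon}^{-n})/\epsilon$. By \eqref{e-transform}, we obtain $\gamma_\epsilon^{-n}\le1-n\epsilon\,\avg_P\,G_F+o(\epsilon)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-delta}]
We first prove \eqref{e-delta} for $c=\delta$, using basis type divisors as in \cite[Theorem 3.6]{XZ21}. Fix $v\in\Val^*_{X,o}$ and a rational number $0<c<\delta$. For sufficiently divisible $k$, choose a basis of $H^0(S,kL)$ compatible with the filtration induced by $v$. Lift it to elements $f_1,\dots,f_M\in\fa_k(\ord_S)$ such that the $v(f_i)$ are the jumping numbers. Put
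$$B_k=\frac{A_0}{kM}\sum_{i=1}^M{\rm div}(f_i),\qquad \pi^*B_k=A_0S+\tilde B_k.$$
Then $\tilde B_k|_S$ is a basis type divisor of $(S,\Delta_S)$. By \cite{BC11,BJ20} and \eqref{e-transform},
$$\lim_{k\to\infty} v(B_k)=A_0\,\avg_P\,G_v=A_0\,\sigma(\ord_S;v).$$
For large $k$, the pair $(S,\Delta_S+c\tilde B_k|_S)$ is klt. By inversion of adjunction \cite[Theorem 4.9]{Kol13}, $(Y,S+D_Y+c\tilde B_k)$ is plt near $S$. So \eqref{e-AY} gives
$$A(v)-A_0r_n=A_{(Y,S+D_Y)}(v)\ \ge\ c\,v(\tilde B_k)=c\,\big(v(B_k)-A_0r_n\big).$$
Let $k\to\infty$ and $c\to\delta$, and apply Theorem \ref{t-sigma}. We get
$$\frac{A(v)}{A_0}-r_n\ \ge\ \delta\big(\sigma(\ord_S;v)-r_n\big)\ \ge\ \frac\delta n\sum_{j=1}^n(r_j-r_n).$$

Conversely, suppose that \eqref{e-delta} holds with some $c>0$. Apply it to the valuations $w_\epsilon$ of Lemma \ref{l-variation}. For these, $r_n=1$ by \eqref{e-AY}, and $\frac1n\sum r_j\ge\gamma_\epsilon$ by \eqref{e-prod}. Thus
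$$\frac{\epsilon A_{(S,\Delta_S)}(F)}{A_0}\ \ge\ c\,(\gamma_\epsilon-1)\ \ge\ c\,\epsilon\,\avg_P\,G_F+o(\epsilon).$$
Since $F$ is arbitrary, \eqref{e-deltadef} gives $\delta\ge c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-delta}]
For $v\in\Val^*_{X,o}$, write $r_j=r_j(\ord_S;v)$, $\bar r=\frac1n\sum r_j$, $\rho=\rho(\ord_S,v)$ and $\kappa=e^\rho=r_1/r_n$.

(1) Suppose $\delta>1$. Since $n\bar r\ge r_1+(n-1)r_n$, we have $1-r_n/\bar r\ge(\kappa-1)/(\kappa+n-1)$. Theorem \ref{t-delta} says that $A(v)/A_0\ge\bar r+(\delta-1)(\bar r-r_n)$. Together with \eqref{e-prod} and \eqref{e-amgm}, this gives
$$\frac{\hvol(v)}{\hvol(\ord_S)}\ \ge\ \Big(1+(\delta-1)\frac{e^\rho-1}{e^\rho+n-1}\Big)^n\cosh^2\!\Big(\frac\rho2\Big).$$
As a function of $\rho$, the right hand side exceeds $1$ for $\rho>0$, has positive derivative at $0$, and grows exponentially. So it is at least $1+c\rho$ for some $c>0$.

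Conversely, assume the inequality in (1), and apply it to $w_\epsilon$. We have $\rho(\ord_S,w_\epsilon)=\log r_1\ge\log\gamma_\epsilon$. Therefore
$$\Big(1+\frac{\epsilon A_{(S,\Delta_S)}(F)}{A_0}\Big)^n\ge\gamma_\epsilon^n\,(1+c\log\gamma_\epsilon).$$
Comparing first order terms gives $nA_{(S,\Delta_S)}(F)\ge(n+c)A_0\,\avg_P\,G_F$. Hence $\delta\ge1+c/n>1$.

(2) Take $v=v^{\rm m}$, and put $\bar s=\frac1n\sum r_j^{-1}$. Theorem \ref{t-delta} gives $A(v^{\rm m})/A_0\ge(1-\delta)r_n+\delta\bar r$. Theorem \ref{t-main} and \eqref{e-prod} give $A_0/A(v^{\rm m})\ge\bar s$. Multiplying these inequalities, we find
$$\delta(\bar r\bar s-1)\le(1-\delta)(1-r_n\bar s).$$
The assertion follows, because
$$\bar r\bar s-1=\frac1{n^2}\sum_{i<j}\frac{(r_i-r_j)^2}{r_ir_j}\ge\frac{(\kappa-1)^2}{n^2\kappa}\qquad\mbox{and}\qquad1-r_n\bar s\le\frac{n-1}n\cdot\frac{\kappa-1}\kappa.\qedhere$$
\end{proof}

\begin{rem}\label{r-TT}
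For $c=\delta\le1$, the right hand side of \eqref{e-delta} is the arithmetic mean of the numbers $\delta r_1,\dots,\delta r_{n-1}$ and $(n-(n-1)\delta)r_n$. Passing to the geometric mean gives
$$\hvol(v)\ge\delta^{n-1}\big(n-(n-1)\delta\big)\,\hvol(\ord_S).$$
For cones, this is the sharp lower bound in \cite[Theorem D]{TT26}.
\end{rem}

\section{Equality at a smooth point}\label{s-equal}

In this section $o\in X$ is smooth and $D=0$. The minimizer $v_0=\ord_o$ is given by the Koll\'ar component $S=\bP^{n-1}$, with $L=\cO(1)$ and $A_0=n$.

Fix regular parameters $z_1,\dots,z_n$. Order the monomials first by degree and then lexicographically. Let $\bin(f)$ be the least monomial occurring in $f$, and let $\bin(\fa)$ be the initial ideal of an ideal $\fa$. For the corresponding coordinate flag on $S$, we identify $P$ with the simplex $\{\beta\in\bR^n_{\ge0}\mid|\beta|=1\}$.

Given $v\in\Val^*_{X,o}$, let $g$ be the extension of $G_v$ to $\bR^n_{\ge0}$ which is homogeneous of degree one. The region under the graph of $g$ is the closed convex cone spanned by the semigroup
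\begin{equation}\label{e-semi}
\{(\beta,i)\in\bN^{n+1}\mid \bin(f)=z^\beta\mbox{ and }v(f)\ge i\mbox{ for some }f\in R\}.
\end{equation}
This semigroup generates $\bZ^{n+1}$. Put ${\bf1}=(1,\dots,1)$.

\begin{lem}\label{l-lift}
For each $\beta\in\bN^n$ there is $f\in R$ with $\bin(f)=z^\beta$ and $v(f)+A(v)\ge g(\beta+{\bf1})$.
\end{lem}

\begin{proof}
We first show that for an $\fm$-primary ideal $\fa$ and rational $t>0$, the multiplier ideals satisfy
\begin{equation}\label{e-mult}
\cJ(\bin(\fa)^t)\subset\bin\big(\cJ(\fa^t)\big).
\end{equation}
Both $\fa$ and $\cJ(\fa^t)$ contain a power of $\fm$, so we may view them as ideals of $\bC[z_1,\dots,z_n]$. A single one parameter subgroup of the diagonal torus degenerates both to their initial ideals. Let $\mathfrak A,\mathfrak J\subset\bC[z_1,\dots,z_n,s]$ be the ideals of the two flat families. The ideals $\cJ(\mathfrak A^t)$ and $\mathfrak J$ agree where $s\ne0$, and $\mathfrak J$ is saturated with respect to $s$. So $\cJ(\mathfrak A^t)\subset\mathfrak J$. The restriction theorem \cite[Theorem 9.5.1]{Laz04} gives $\cJ(\bin(\fa)^t)\subset\cJ(\mathfrak A^t)|_{s=0}$, and \eqref{e-mult} follows.

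Let $0<c<g(\beta+{\bf1})$ be rational. By Lemma \ref{l-KK} applied to \eqref{e-semi}, there is a positive integer $N$ such that $z^{N(\beta+{\bf1})}\in\bin(\fa)$, where $\fa=\fa_{Nc}(v)$. For rational $0<t<1/N$, we then have $z^\beta\in\cJ(\bin(\fa)^t)$. By \eqref{e-mult}, there is $f\in\cJ(\fa^t)$ with $\bin(f)=z^\beta$. The valuative description of multiplier ideals \cite{JM12,BdFFU15} gives
$$v(f)+A(v)\ge t\,v(\fa)\ge tNc.$$
The right hand side can be made arbitrarily close to $g(\beta+{\bf1})$. Since each $R/\fa_\lambda(v)$ has finite length, $v$ takes only finitely many values on $R$ below any given bound. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-equal}]
The stated valuations and ideals give equality by the first example of Section \ref{s-exam}. We prove the converses.

(1) If equality holds in \eqref{e-main}, then \eqref{e-chain} and \eqref{e-transform} give $A(v)=n\,\avg_P\,g$. On the other hand, Lemma \ref{l-lift} with $\beta=0$ and Jensen's inequality give
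$$A(v)\ge g({\bf1})\ge n\,\avg_P\,g.$$
So both inequalities are equalities. Hence, on the interior of the orthant, $g$ coincides with a supporting linear function $\sum w_i\beta_i$ at ${\bf1}$, and $\sum w_i=A(v)$.

Now apply Lemma \ref{l-lift} to the monomials $z_i$. We obtain $f_i\in R$ with $\bin(f_i)=z_i$ and $v(f_i)\ge w_i$. The linear parts of the $f_i$ form a triangular system, so $f_1,\dots,f_n$ are regular parameters. By \cite[Corollary 5.4]{JM12}, one has $A(v)\ge\sum v(f_i)$, with equality only if $v$ is monomial in the $f_i$. Since $\sum v(f_i)\ge\sum w_i=A(v)$, this proves (1).

(2) Suppose $\lct(\fa)=\sum r_j$, where $r_j=r_j(v_0;\fa)$. Let $v$ be a divisorial valuation computing $\lct(\fa)$ with $v(\fa)=1$, and put $r_j'=r_j(v_0;v)$. By \eqref{e-main}, $\sum r'_j\le A(v)=\sum r_j$. Since $\fa\subset\fa_1(v)$, we have $e_j(v_0;v)\le e_j(v_0;\fa)$. With $r_{n+1}=0$, summation by parts gives
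$$0\ \ge\ \sum_{j=1}^n(r_j'-r_j)\ \ge\ \sum_{j=1}^nr_j\log\frac{r'_j}{r_j}=\sum_{j=1}^n(r_j-r_{j+1})\log\frac{e_j(v_0;\fa)}{e_j(v_0;v)}\ \ge\ 0.$$
Hence $r'_j=r_j$ for all $j$. In particular $e(\fa)=\vol(v)$, and $v$ gives equality in \eqref{e-main}. By (1), after changing the parameters $z_i$, the valuation $v$ is monomial. Its weights are the rational numbers $r_i$.

Choose a positive integer $k$ such that all $k/r_i$ are integers. Then $\fa_k(v)$ is the integral closure of $(z_1^{k/r_1},\dots,z_n^{k/r_n})$. It contains $\fa^k$ and has the same multiplicity. By Rees' theorem \cite[Theorem 11.3.1]{SH06}, it is the integral closure of $\fa^k$. Restricting to the $i$-th coordinate axis, we see that $d_i=1/r_i$ is the vanishing order of $\fa$ on that axis, so it is an integer. The $k$-th powers of $\fa$ and of $(z_1^{d_1},\dots,z_n^{d_n})$ have the same integral closure, and hence so do the ideals themselves.
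\end{proof}

\section{Examples}\label{s-exam}

The examples below show that the inequalities are sharp. In all of them $D=0$.

\begin{enumerate}
\item Let $o\in X$ be smooth, $v_0=\ord_o$, and $\fa=(z_1^{d_1},\dots,z_n^{d_n})$ with $d_1\le\dots\le d_n$. On a general smooth $j$-dimensional subvariety through $o$, the functions $z_1,\dots,z_j$ are parameters and $(z_1^{d_1},\dots,z_j^{d_j})$ is a reduction of $\fa$. By (M2), $e_j=d_1\cdots d_j$. So $r_j=1/d_j$, and $\lct(\fa)=\sum r_j$.

By scaling and monotonicity of the $e_j$, the monomial valuation $v$ with real weights $w_1\ge\dots\ge w_n>0$ has $r_j=w_j$. Since $A(v)=\sum w_j$, equality holds in \eqref{e-main}. For the weights $(1+s,1,\dots,1,1-s)$ with $0\le s<1$, we get
\begin{equation}\label{e-example}
\rho=\log\frac{1+s}{1-s},\qquad\frac{\hvol(v)}{\hvol(v_0)}=\frac1{1-s^2}=\cosh^2\!\Big(\frac\rho2\Big).
\end{equation}
So Theorem \ref{t-cosh} is sharp for all $n$ and $\rho$.

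\item Let $X=\{z_0z_1+z_2^2+\dots+z_n^2=0\}\subset\bC^{n+1}$. A smooth quadric is K-semistable, so $v_0=\ord_o$ is the minimizer. The weights $(1+s,1-s,1,\dots,1)$ define a valuation $v$ with $A(v)=n-1$ and $\vol(v)=2/(1-s^2)$. Thus \eqref{e-example} holds again. This gives equality in Theorem \ref{t-cosh}, and therefore also in \eqref{e-main}.

\item Let $X=\{z_1^2+\dots+z_n^2+z_{n+1}^k=0\}$, with $n\ge3$ and $k>\frac{2(n-1)}{n-2}$. Put $t_0=\frac{n-2}{n-1}$. For $t\ge t_0$, the weights $(1,\dots,1,t)$ define a valuation $v_t$ with $A(v_t)=n-2+t$ and $\vol(v_t)=2/t$. Li and Xu showed that $v_{t_0}$ is the minimizer \cite[Section 7]{LX20}.

By Lemma \ref{l-extreme}, the weights of $v_t$ relative to $v_{t_0}$ satisfy $r_1=t/t_0$ and $r_n=1$. Their product is $t/t_0$, so $r_2=\dots=r_n=1$. Since $A(v_{t_0})=nt_0$,
$$\frac{A(v_{t_0})}n\sum_{j=1}^nr_j=t+(n-1)t_0=A(v_t).$$
So equality holds in \eqref{e-main} for all $t\ge t_0$. Here $\ord_o=v_1$ is not a minimizer. By Theorem \ref{t-main}, the inequalities \eqref{e-main} and \eqref{e-mainideal} both fail on $X$ if one takes $v_0=\ord_o$, as in the smooth case.
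\end{enumerate}

\begin{thebibliography}{BdFFU15}

\bibitem[AKL14]{AKL14} D. Anderson, A. K\"uronya and V. Lozovanu, Okounkov bodies of finitely generated divisors, {\it Int. Math. Res. Not.} (2014).

\bibitem[Bai]{Bai} B. Baily, Homogeneous ideals with minimal singularity thresholds, preprint.

\bibitem[Biv17]{Biv17} C. Bivi\`a-Ausina, Log canonical threshold and diagonal ideals, {\it Proc. Amer. Math. Soc.} {\bf 145} (2017).

\bibitem[Blu18]{Blu18} H. Blum, Existence of valuations with smallest normalized volume, {\it Compos. Math.} {\bf 154} (2018).

\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, {\it Adv. Math.} {\bf 365} (2020).

\bibitem[BLQ24]{BLQ24} H. Blum, Y. Liu and L. Qi, Convexity of multiplicities of filtrations on local rings, {\it Compos. Math.} {\bf 160} (2024).

\bibitem[BC11]{BC11} S. Boucksom and H. Chen, Okounkov bodies of filtered linear series, {\it Compos. Math.} {\bf 147} (2011).

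\bibitem[BdFFU15]{BdFFU15} S. Boucksom, T. de Fernex, C. Favre and S. Urbinati, Valuation spaces and multiplier ideals on singular varieties, in {\it Recent advances in algebraic geometry}, Cambridge Univ. Press, 2015.

\bibitem[Cut14]{Cut14} S. D. Cutkosky, Asymptotic multiplicities of graded families of ideals and linear series, {\it Adv. Math.} {\bf 264} (2014).

\bibitem[CSS19]{CSS19} S. D. Cutkosky, P. Sarkar and H. Srinivasan, Mixed multiplicities of filtrations, {\it Trans. Amer. Math. Soc.} {\bf 372} (2019).

\bibitem[dFEM04]{dFEM04} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, Multiplicities and log canonical threshold, {\it J. Algebraic Geom.} {\bf 13} (2004).

\bibitem[DP14]{DP14} J.-P. Demailly and H. H. Pham, A sharp lower bound for the log canonical threshold, {\it Acta Math.} {\bf 212} (2014).

\bibitem[FO18]{FO18} K. Fujita and Y. Odaka, On the K-stability of Fano varieties and anticanonical divisors, {\it Tohoku Math. J.} {\bf 70} (2018).

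\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, Valuations and asymptotic invariants for sequences of ideals, {\it Ann. Inst. Fourier} {\bf 62} (2012).

\bibitem[KK12]{KK12} K. Kaveh and A. G. Khovanskii, Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory, {\it Ann. of Math.} {\bf 176} (2012).

\bibitem[Kol13]{Kol13} J. Koll\'ar, {\it Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[Laz04]{Laz04} R. Lazarsfeld, {\it Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[Li17]{Li17} C. Li, K-semistability is equivariant volume minimization, {\it Duke Math. J.} {\bf 166} (2017).

\bibitem[Li18]{Li18} C. Li, Minimizing normalized volumes of valuations, {\it Math. Z.} {\bf 289} (2018).

\bibitem[LX18]{LX18} C. Li and C. Xu, Stability of valuations: higher rational rank, {\it Peking Math. J.} {\bf 1} (2018).

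\bibitem[LX20]{LX20} C. Li and C. Xu, Stability of valuations and Koll\'ar components, {\it J. Eur. Math. Soc.} {\bf 22} (2020); arXiv:1604.05398.

\bibitem[Liu18]{Liu18} Y. Liu, The volume of singular K\"ahler--Einstein Fano varieties, {\it Compos. Math.} {\bf 154} (2018).

\bibitem[LXZ22]{LXZ22} Y. Liu, C. Xu and Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, {\it Ann. of Math.} {\bf 196} (2022).

\bibitem[SH06]{SH06} I. Swanson and C. Huneke, {\it Integral closure of ideals, rings, and modules}, Cambridge Univ. Press, 2006.

\bibitem[TT26]{TT26} T. N. Trung and H. L. Truong, Normalized volumes and reduction modulo primes, arXiv:2612.24832.

\bibitem[Xu20]{Xu20} C. Xu, A minimizing valuation is quasi-monomial, {\it Ann. of Math.} {\bf 191} (2020).

\bibitem[XZ21]{XZ21} C. Xu and Z. Zhuang, Uniqueness of the minimizer of the normalized volume function, {\it Camb. J. Math.} {\bf 9} (2021); arXiv:2005.08303.

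\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, Stable degenerations of singularities, {\it J. Amer. Math. Soc.} {\bf 38} (2025); arXiv:2205.10915.

\bibitem[Zha95]{Zha95} S. Zhang, Positive line bundles on arithmetic varieties, {\it J. Amer. Math. Soc.} {\bf 8} (1995).

\end{thebibliography}

\end{document}
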